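\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newenvironment{pf}{\medskip\noindent{\it Proof --- \ }}{\hfill$\Box$\par\bigbreak}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\HH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\hot}{\widehat\otimes}
\DeclareMathOperator{\gr}{gr}
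\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ch}{Ch}

\title[Hecke eigensystems of definite groups]{On the number of Hecke eigensystems of a definite semisimple group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

Let $G\neq1$ be a connected semisimple group over $\Q$ with $G(\R)$ compact, $S$ a finite set of primes outside which $G$ has a reductive model, and $K_f=K_S\times\prod_{\ell\notin S}G(\Z_\ell)$ a compact open subgroup of $G(\Af)$. For a dominant weight $\lambda$, with irreducible representation $V_\lambda$, the algebraic modular forms of weight $\lambda$ and level $K_f$ make up the space
$$M(\lambda,K_f)=\bigoplus_{\pi_\infty\simeq V_\lambda^\vee}m(\pi)\,\pi_f^{K_f},$$
where $m(\pi)$ is the multiplicity of the automorphic representation $\pi$ (see \cite{Gr}). Let $\mu$ be the sum of the positive coroots, set $|\lambda|=\langle\lambda,\mu\rangle$, and let $d$ be the dimension of a Borel subgroup of $G_\C$. By Weyl's dimension formula,
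$$\sum_{|\lambda|\leq k}\dim M(\lambda,K_f)\ll k^d.$$
Let $R(k)$ be the number of {\it distinct} systems of eigenvalues of the Hecke operators outside $S$ on these spaces. For $p\notin S$, let $\TT$ be the big $p$-adic Hecke algebra of tame level $K_f^p$, which interpolates all these systems.

\medskip
\noindent{\bf Questions:} Is $R(k)$ as large as the dimension allows, or can the spectrum be highly degenerate? Is the dimension of $\TT$ as large as $1+d$?
\medskip

Arthur's conjectures lead one to expect that a typical eigensystem has bounded multiplicity. For classical groups this can be approached through endoscopy and the multiplicity one theorems for ${\rm GL}_n$ (see \cite{Ar}). For a group such as $E_8$ no comparison with ${\rm GL}_n$ is available. Equidistribution of Satake parameters \cite{ShT} shows that a single eigensystem takes up a negligible share of the spectrum, but it is far from giving the order of magnitude of $R(k)$. When the level varies, multiplicities are known to be unbounded for the split group $G_2$ \cite{GGJ}.

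The second question is the lower bound in a conjecture of Emerton \cite{Em}, which predicts in our setting that $\TT$ is noetherian of Krull dimension $1+d$. For modular forms, the lower bound comes from the infinite fern of Gouv\^ea and Mazur \cite{GM}. For unitary groups, see Hernandez and Schraen \cite{HS} and the earlier work cited there. These proofs take place in deformation spaces of Galois representations, which are also unavailable for a general $G$.

In this paper we answer the first question for every $G$, and the second one at large split primes, in the form given by Theorem B. We use neither endoscopy nor Galois representations.

\bigskip
{\bf Theorem A:} {\it For all $G$ and $K_f$ as above, there are $c,C>0$ such that
$$c\,k^d\leq R(k)\leq C\,k^d$$
for all large $k$.}
\bigskip

It follows that at least half of these eigensystems have an eigenspace of bounded dimension in $\bigoplus_{|\lambda|\leq k}M(\lambda,K_f)$. In particular, {\it a positive proportion of the automorphic representations of $G$ of level $K_f$ have bounded multiplicity, and share their Satake parameters with boundedly many members of the family $|\lambda|\leq k$.} We know of no earlier result of this kind for exceptional groups.

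\bigskip
{\bf Theorem B:} {\it Let $p\notin S$ be a prime at which $G$ splits, large in terms of the root datum of $G$. There are Hecke operators $t_1,\dots,t_d$ such that every closed noetherian subring of $\TT$ containing them has Krull dimension at least $1+d$. In particular, $\dim\TT\geq1+d$ if $\TT$ is noetherian.}
\bigskip

Let us describe the proof. Hecke operators are matrices over an Iwasawa algebra. This algebra has a valuation whose graded ring is a polynomial ring $\F_p[\eps,\xi]$, where $\eps$ is the symbol of $p$ and $\xi\in\g^*$. The commuting Hecke matrices have finitely many joint ``eigenvalues'', that we call {\it branches}, and each branch has a field of symbols $\kappa$. Theorems A and B follow if some $\kappa$ has transcendence degree at least $d$ over $\F_p(\eps)$. Up to a shift, the integer $|\lambda|$ is a root of a polynomial whose coefficients are Casimir operators, so it has a symbol too. We say that a branch {\it sees the weight} if this symbol is algebraic over $\kappa$. The first ingredient is that this one algebraic relation forces $d$ of them.

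\bigskip
{\bf Theorem C:} {\it If a branch sees the weight, its field of symbols has transcendence degree at least $d$ over $\F_p(\eps)$.}
\bigskip

See Theorem \ref{thmC}. The proof uses an idea of Sorgdrager \cite{So}: at suitable radii the symbol of a Casimir operator is a polynomial in $\eps$, and its coefficients give separate constraints on a finitely generated Iwasawa module. We count these constraints with a theorem of Mishchenko and Fomenko \cite{MF}.

It remains to show that the Hecke operators do see the weight. The reason is that $|\lambda|$ can be read from the denominators of a Hecke operator $T_\ell$ at another prime $\ell$. Gouv\^ea \cite{Go} observed that the slopes of $T_\ell$ on modular forms of weight $k$ are almost always at most $k/(\ell+1)$; see \cite{LTXZ} for results on this conjecture. The second ingredient is a weak form of this phenomenon for every $G$.

\bigskip
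{\bf Theorem D:} {\it Let $\ell$ be a large split prime and $k\geq\ell^2$. At a sufficiently small level, a positive proportion of the elementary divisors of the operators $\ell^{|\lambda|}T_\ell$, $|\lambda|\leq k$, have valuation $O(k/\ell)$. The constants do not depend on $\ell$.}
\bigskip

See Theorem \ref{thmD}. The primes $p$ and $\ell$ are linked by the box principle and the product formula, as in transcendence theory. If no branch sees the weight, we show that a Hecke operator of small degree is almost determined in weight $n$ by its values in much smaller weights. Its denominators are then too small for Theorem D.

Let us be clear about what is not proved. We obtain a positive proportion of the spectrum, not a proportion tending to one. Accordingly, Theorem B bounds the dimension of at least one local factor of $\TT$, not of each of them. We do not prove that $\TT$ is noetherian.

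\section{Algebraic modular forms and the Iwasawa algebra}

\subsection{The setting}\label{setting}
Let $D=\dim G$, let $r_G$ be the absolute rank, $N$ the number of positive roots, $\rho$ their half-sum and $W$ the Weyl group. Thus $D=r_G+2N$ and $d=r_G+N$. Fix $p$ as in Theorem B. Let $\cL$ be the set of primes $\ell\notin S\cup\{p\}$ at which $G$ splits; it has positive density. For $\ell\in\cL$ set $T_\ell=[G(\Z_\ell)\mu(\ell)G(\Z_\ell)]$, and let $\HH$ be the polynomial ring $\Z[T_\ell:\ell\in\cL]$. The letters $c,C$ denote positive constants. They, and all implied constants, may depend on fixed data, but never on $k$ or $\ell$.

Let $K$ be the kernel of $G(\Z_p)\to G(\F_p)$ and set $K'=K_f^pK$. As $K$ is torsion free and $G(\R)$ is compact, $G(\Q)$ acts freely on $G(\Af)/K'$. Hence $X=G(\Q)\backslash G(\Af)/K_f^p$ is a union of free $K$-orbits $x_1K,\dots,x_rK$. For a $K$-module $V$, set
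$$M(V)=\{\phi:X\to V,\ \phi(xu)=u^{-1}\phi(x)\ \ \forall u\in K\}\simeq V^r.$$
A Hecke operator prime to $p$ acts on $M(V)$ by a matrix in $M_r(\Z[K])$ which does not depend on $V$. The algebra $\TT$ is the closure in $M_r(\Lambda)$, where $\Lambda=\Z_p[[K]]$, of the ring of Hecke operators outside $S\cup\{p\}$. The module $M(V_\lambda(\Q_p))$ is a $\Q_p$-form of $M(\lambda,K')$, and there is a similar description over $\Q_\ell$ for $\ell\in\cL$ \cite{Gr}. The action of $\HH$ on these spaces is semisimple.

\subsection{Truncated ranks}
Norms are written additively. Let $f$ be an endomorphism of an $n$-dimensional normed space over a complete discretely valued skew field, and write $v(f)$ for its operator valuation. In suitable orthogonal bases of the source and the target, $f$ is diagonal. The amounts by which it raises the valuations of the basis vectors are its {\it exponents}. Let $\rk_a(f)$ be the number of exponents $\leq a$. This is the least rank of a map $f'$ with $v(f-f')>a$, and also the largest dimension of a subspace on which $v(fx)\leq v(x)+a$. If $v(f),v(g)\geq0$, it follows that
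\begin{equation}\label{sylv}
\rk_a(fg)\leq\min(\rk_af,\rk_ag),\qquad \rk_{a+b}(fg)\geq\rk_af+\rk_bg-n.
\end{equation}
We use the same notation for compact operators over $\Q_\ell$.

\subsection{Symbols}\label{symbols}
Let $X_1,\dots,X_D$ be a Chevalley basis of $\g={\rm Lie}\,G_{\Z_p}$ and $b_i=[\exp(pX_i)]-1$. The elements of $\Lambda$ are the series $\sum a_\alpha b^\alpha$ with $a_\alpha\in\Z_p$. For $\nu\geq0$, set $e=p^\nu(p-1)$ and
$$v\Big(\sum a_\alpha b^\alpha\Big)=\min_\alpha\,\big(e\,v_p(a_\alpha)+|\alpha|\big).$$
By \cite[\S4]{ST}, $v$ is a valuation and $\gr\Lambda$ is the commutative polynomial ring $\F_p[\eps,\xi_1,\dots,\xi_D]$, where $\eps$ and $\xi_i$ are the symbols of $p$ and $b_i$. The integer $\nu$ will be fixed once and for all, large enough for Lemma \ref{stab} below. Let $\cD$ be the completion of $\Lambda[1/p]$, let $\cQ\supset\cD$ be the completion of the skew field of fractions of $\Lambda$, and set $\F=\F_p(\eps,\xi)$.

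The algebra $\cD$ contains $U(\g)$, through $X_i=p^{-1}\log(1+b_i)$, and the center $Z(\g)$ is central in $\cQ$. By the choice of $e$, the logarithm has exactly two terms of least valuation, those of degrees $p^\nu$ and $p^{\nu+1}$. So $v(X_i)=\omega:=p^\nu-(\nu+1)e<0$, and the symbol of $X_i$ is
\begin{equation}\label{symX}
\eps^{-\nu-1}\zeta_i,\qquad\text{where }\ \zeta_i=\xi_i^{p^\nu}+\eps^{-1}\xi_i^{p^{\nu+1}}.
\end{equation}

By Harish-Chandra's isomorphism there is a monic polynomial
$$\Phi(Y)=\sum_iz_iY^{|W|-i}\in Z(\g)[Y]$$
which acts on $V_\lambda$ as $\prod_{w\in W}(Y-\langle\lambda+\rho,w\mu\rangle)$. The element $z_i$ has degree $\leq i$ in $U(\g)$, and it is $p$-integral as $p$ is large. Let $z_i^0\in{\rm Sym}^i\g$ be its part of degree $i$, an invariant polynomial on $\g^*$. Set
$$\varphi(Y,\cdot)=\sum_iz_i^0\,Y^{|W|-i},\qquad\Psi(Y)=\varphi(Y,\zeta)\in\F_p[\xi][\eps^{-1},Y].$$
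By \eqref{symX}, $v(z_i)\geq i\omega$, and the class of $z_i$ in degree $i\omega$ is $\eps^{-i(\nu+1)}z_i^0(\zeta)$.

\begin{lemma}\label{pencil}
For $p$ large, $\Psi$ is absolutely irreducible as a polynomial in $(\eps^{-1},Y)$ over $\F_p(\xi)$, and its coefficients generate a subfield of $\F_p(\xi)$ of transcendence degree at least $d$.
\end{lemma}

\begin{pf}
We may assume $\nu=0$. Let us first work in characteristic $0$. As $G$ is connected, a monic factor of $\varphi$ has invariant coefficients. On the dual of a Cartan subalgebra, $\varphi$ is the product of the distinct linear forms $Y-w\mu$, which $W$ permutes transitively. So $\varphi$ is absolutely irreducible. By the theorems of Bertini and Noether (\cite[Thm. 6.3]{Jo}, \cite[\S9.4]{FJ}), there is a nonzero $\Delta_1\in\Z[\xi,\xi']$ such that $\varphi(Y,\xi+y\xi')$ is absolutely irreducible in $(y,Y)$, over any field, whenever $\Delta_1(\xi,\xi')\neq0$.

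Let $P_1,\dots,P_{r_G}$ be basic invariants on $\g^*$; their degrees add up to $d$. They are integral over the ring generated by the $z_i^0$, because $W\mu$ spans the Cartan subalgebra. By \cite{MF}, for $\xi'$ regular semisimple the coefficients of $y^a$ in $P_i(\xi+y\xi')$, $a<\deg P_i$, are algebraically independent functions of $\xi$. So their Jacobian matrix with respect to $\xi$ has a nonzero minor $\Delta_2(\xi,\xi')$ of size $d$.

Now reduce modulo a large $p$ and set $\xi'_i=\xi_i^p$, $y=\eps^{-1}$. Distinct monomials of degree $<p$ remain distinct, so $\Delta_1\Delta_2$ remains nonzero. This proves the irreducibility. As $d(\xi_i^p)=0$, it also shows that the coefficients of the $P_i(\zeta)\in\F_p[\xi][y]$ generate a field of transcendence degree $\geq d$. If $k_0$ is the field generated by the coefficients of $\Psi$, each $P_i(\zeta)$ is integral over $k_0[y]$. Specializing $y$ in $\overline\F_p$, we see that its coefficients are algebraic over $k_0$.
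\end{pf}

\section{The branches of the Hecke algebra}

\subsection{Valuations attached to commuting matrices}
The commutative ring $\cA=\HH\otimes Z(\g_{\Q_p})$ acts on the right $\cQ$-vector space $V=\cQ^r$. Write $V=\bigoplus_jV_j$, where the $V_j$ are indecomposable $\cA$-stable subspaces. We call the indices $j$ the {\it branches}.

\begin{prop}\label{branch}
For each $j$ there is a valuation $w_j:\cA\to\frac1{r!}\Z\cup\{\infty\}$, possibly infinite on nonzero elements, such that $w_j\geq v$ and:
\begin{itemize}
\item[(i)] every simple subquotient of $V_j$ has a norm with values in $\frac1{r!}\Z$ such that $v(tx)=w_j(t)+v(x)$ for all $t\in\cA$ and all $x$;
\item[(ii)] if $v(t)\geq0$, then $v(t^r|V_j)\geq w_j(t)-C$; if moreover $w_j(t)<\infty$, then $t|V_j$ has an inverse of valuation $\geq-r\,w_j(t)-C$.
\end{itemize}
\end{prop}

\begin{pf}
By Fitting's lemma, $t\in\cA$ is nilpotent or invertible on $V_j$. In the first case set $w_j(t)=\infty$. In the second, for $x\neq0$ let $t^nx=\sum_{i<n}t^ix\,a_i$ be the first linear relation, and set $s(x)=\min_iv(a_i)/(n-i)$. Declare the $t^ix$, $i<n$, orthogonal of valuations $i\,s(x)$. On their span, $t$ raises valuations by at least $s(x)$, and the induced graded map is a companion matrix which is not nilpotent. Let $w_j(t)$ be the minimum of $s(x)$ over a basis of $V_j$.

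The semilinear map $\sigma(x)=t^{r!}x\,b_1^{-r!\,w_j(t)}$ is power bounded and not topologically nilpotent. It preserves a lattice over the valuation ring of $\cQ$. Fitting's lemma modulo the powers of the uniformizer $b_1$ splits this lattice as $L'\oplus L''$, with $\sigma$ bijective on $L'\neq0$ and topologically nilpotent on $L''$. The span of $L'$ is the set of $x$ with $(\sigma^{-i}x)_{i\geq0}$ bounded, and that of $L''$ is the set of $x$ with $\sigma^ix\to0$. Both are $\cA$-stable, so $L''=0$. Thus
$$v(t^ix)-v(x)-i\,w_j(t)\quad\text{is bounded for }i\in\Z,\ x\neq0.$$
This gives $w_j\geq v$, and it remains true on a simple subquotient $V'$.

For finitely many invertible $t_1,\dots,t_n$, the norm
$$x\mapsto\min_{\alpha\in\Z^n}\Big(v(t^\alpha x)-\sum_i\alpha_iw_j(t_i)\Big)$$
on $V'$ satisfies (i) for these $t_i$. Shift it so that its minimum on a fixed basis is $0$, and take a limit along an ultrafilter as the finite set grows. We get a nontrivial seminorm satisfying (i) for all invertible $t$. It satisfies (i) for nilpotent $t$ too, since these kill $V'$. Its kernel is $\cA$-stable, hence zero. This proves (i), which implies that $w_j$ is a valuation.

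In a fixed basis adapted to a composition series, an element $t$ with $v(t)\geq0$ is block triangular with entries of valuation $\geq-C$. By (i), its diagonal blocks have valuation $\geq w_j(t)-C$ and their inverses have valuation $\geq-w_j(t)-C$. Part (ii) follows.
\end{pf}

Let $\kappa_j\supset\F_p(\eps)$ be the fraction field of the graded ring of $\HH\otimes\Q_p$ for $w_j$. For a simple subquotient $V'$ of $V_j$, it acts on the finite dimensional $\F$-vector space $\gr V'\otimes_{\gr\cQ}\F$. Fix a simple {\it quotient} $V'_j$ of $V_j$, and a residue field $E_j$ of the commutative $\F$-algebra generated by this action. Then $E_j$ is a finite extension of $\F$ containing $\kappa_j$.

\begin{definition}
The branch $j$ {\rm sees the weight} if some root of $\Psi$ in $\overline E_j$ is algebraic over $\kappa_j$.
\end{definition}

\begin{thm}\label{thmC}
If $j$ sees the weight, then ${\rm tr.deg}(\kappa_j/\F_p(\eps))\geq d$.
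\end{thm}

\begin{thm}\label{key}
At least one branch sees the weight.
\end{thm}

\subsection{First reduction toward Theorems A and B}\label{reduction}
Let us show that these two statements imply Theorems A and B. They provide a branch $j$ and $t_1,\dots,t_d\in\HH\otimes\Z_p$ whose symbols are algebraically independent over $\F_p(\eps)$. By approximation we may take them in $\HH$. For a polynomial $f=\sum a_\alpha Y^\alpha$ in $d$ variables over $\Z_p$, we then have
\begin{equation}\label{gauss}
v(f(t))\leq w_j(f(t))=\min_\alpha\Big(e\,v_p(a_\alpha)+\sum_i\alpha_iw_j(t_i)\Big).
\end{equation}
Let $\TT'\subset\TT$ be a closed noetherian subring containing the $t_i$. The ideal $\mathfrak a=\{t\in\TT',\ v(t)\geq1\}$ has finite index and lies in the Jacobson radical. By \eqref{gauss}, $\TT'/\mathfrak a^n$ has length $\gg n^{1+d}$. This proves Theorem B.

By \eqref{gauss} and the next lemma, no primitive polynomial of degree $\leq ck$ in the $t_i$ kills all the $M(\lambda,K_f)$ with $|\lambda|\leq k$. As $\HH$ acts semisimply, $R(k)\gg k^d$. This proves Theorem A.

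\begin{lemma}
If $t\in\HH\otimes\Z_p$ kills $M(\lambda,K_f)$ for all $|\lambda|\leq k$, then $v(t)\geq ck-C$.
\end{lemma}

\begin{pf}
Embed $G$ in ${\rm SL}_n$ over $\Z_p$. The operator $t$ kills the functions on $X$ which are polynomials of degree $\leq ck$ in the matrix entries on each $G(\Z_p)$-orbit. Write $u=\prod_i\exp(pX_i)^{y_i(u)}$ for $u\in K$. The coefficient $a_\alpha$ of $b^\alpha$ in the $(i,i')$ entry of $t$ is $(tF)(x_i)$, where $F$ is supported on $x_{i'}K$ and $F(x_{i'}u^{-1})=\binom{y(u)}{\alpha}$.

The functions $y_i$, extended by zero, are restrictions of locally analytic functions on $M_n(\Z_p)$. So on a $G(\Z_p)$-orbit, $F$ is the restriction of a function which is analytic on balls of a fixed radius, with norm $\leq C^{1+|\alpha|}$. By Amice's theorem \cite{Am}, truncating its Mahler series in degree $ck$ makes an error of size $\leq C^{1+|\alpha|}p^{-c'k}$. Averaging over the finite stabilizer of the orbit gives a function on $X$ killed by $t$. Hence $v_p(a_\alpha)\geq c'k-C(1+|\alpha|)$. Since also $v_p(a_\alpha)\geq0$, the lemma follows.
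\end{pf}

\subsection{Proof of Theorem \ref{thmC}}
Let $\Lambda_2=\Z_p[[K\times K]]$, so that $\gr\Lambda_2=\F_p[\eps,\xi,\xi']$. Let $J\subset\Lambda^r\hot\Lambda^r=\Lambda_2^{r^2}$ be the $p$-saturation of the sum of the images of the operators $t\otimes1-1\otimes t$, $t\in\HH$. This right submodule does not depend on $\nu$. The next lemma is of a known type (compare \cite[\S4]{ST} and \cite{So}).

\begin{lemma}\label{stab}
For $\nu$ large, $\gr J$ is generated by vectors with entries in $\F_p[\xi,\xi']$.
\end{lemma}

\begin{pf}
The filtration of $\Lambda_2/p$ does not depend on $\nu$. Choose $f_1,\dots,f_n\in J$ such that the symbols of their reductions $\bar f_i$ generate $\gr(J/pJ)$. If $e>\max v(\bar f_i)$, then $f_i$ and $\bar f_i$ have the same symbol. Dividing modulo $p$ and lifting, we can write any $f\in J$ as $\sum f_ia_i+pf'$, with all terms of valuation $\geq v(f)$. As $J$ is saturated, $f'\in J$. We repeat this with $f'$ until the remainder has valuation $>v(f)$.
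\end{pf}

Consequently, the associated primes of $\gr(\Lambda_2^{r^2}/J)$ have the form $\mathfrak P[\eps]$, with $\mathfrak P$ a prime of $\F_p[\xi,\xi']$.

The ring $\cR=\cQ\hot_{\Q_p}\cQ$ is complete, and $\gr\cR=\gr\cQ\otimes_{\F_p[\eps^{\pm1}]}\gr\cQ$ is a localization of $\gr\Lambda_2$. We use the standard facts on good filtrations over such rings \cite{LO}. For a finitely generated $\cR$-module, let $\Ch$ be the support of its graded module, localized to ${\rm Spec}(\F\otimes_{\F_p(\eps)}\F)$. It does not depend on the good filtration, and in a short exact sequence the middle support is the union of the two others. Set
$$\cN=(\Lambda_2^{r^2}/J)\otimes_{\Lambda_2}\cR=(V\hot V)\Big/\sum_{t\in\HH}{\rm Im}(t\otimes1-1\otimes t).$$
As $\gr\cR$ is flat over $\gr\Lambda_2$, the module $\gr\cN$ is a localization of $\gr(\Lambda_2^{r^2}/J)$. The same construction with $V_j$ in place of $V$ gives a direct summand $\cN_j$ of $\cN$. With the induced filtration $\gr\cN_j\subset\gr\cN$, so each minimal point of $\Ch(\cN_j)$ comes from a prime $\mathfrak P[\eps]$.

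Let $\delta={\rm tr.deg}(\kappa_j/\F_p(\eps))$, and let $L$ be the fraction field of $(\HH\otimes\Q_p)/w_j^{-1}(\infty)$. By Proposition \ref{branch} (i), the simple subquotients $V',V''$ of $V_j$ are normed vector spaces over the discretely valued field $L$. The module $\cN_j$ is a successive extension of quotients of the modules $V'\hot_LV''$, and it surjects onto $V_j'\hot_LV_j'$. Orthogonal bases over the completion of $L$ show that
$$\gr(V'\hot_LV'')=\gr V'\otimes_{\gr L}\gr V''.$$
So $\Ch(V'\hot_LV'')$ is a finite union of images of schemes ${\rm Spec}(E'\otimes_{\kappa_j}E'')$, with $E',E''$ finite over $\F$. We deduce two facts. Every point of $\Ch(\cN_j)$ has transcendence degree $\leq2D-\delta$ over $\F_p(\eps)$, and $\Ch(\cN_j)$ contains the image of ${\rm Spec}(E_j\otimes_{\kappa_j}E_j)$.

Choose two embeddings $\iota_1,\iota_2$ of $\overline E_j$ in a large field, which agree on the algebraic closure $\overline\kappa_j$ and have algebraically independent images over it. They define a point of $\Ch(\cN_j)$ of transcendence degree $2D-\delta$, which is therefore minimal. It follows that $\eps$ is transcendental over $k_1=\F_p(\iota_1\xi,\iota_2\xi)$, and that $k_1$ has transcendence degree $2D-\delta$ over $\F_p$.

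If $j$ sees the weight, $\iota_1\Psi$ and $\iota_2\Psi$ have a common root. By Lemma \ref{pencil} these monic polynomials are irreducible over $k_1(\eps)$, so they are equal. By the same lemma, $\F_p(\iota_1\xi)$ and $\F_p(\iota_2\xi)$ then share a subfield of transcendence degree $\geq d$. Hence $2D-\delta\leq2D-d$. \hfill$\Box$

\medskip
The remaining sections prove Theorem \ref{key}. We shall use its failure through the following lemma. For $f=\sum t_iY^i$ with $t_i\in\HH\otimes\Z_p$, let ${\rm Res}(f)\in\cA$ be the resultant of $\Phi$ and $f$, that is, the product of the values of $f$ at the roots of $\Phi$.

\begin{lemma}\label{nocancel}
If $j$ does not see the weight, then
$$w_j({\rm Res}(f))=|W|\,\min_i\,(w_j(t_i)+i\omega).$$
\end{lemma}

\begin{pf}
The resultant is an integral combination of monomials $t_{i_1}\cdots t_{i_{|W|}}\prod_az_a^{n_a}$ with $\sum an_a=\sum i_s$. So it raises valuations on $V_j'$ by at least the stated amount, which we may assume finite. Let $\bar f\in\kappa_j[Y]$ be the nonzero polynomial formed with the symbols of the $t_i$ that achieve the minimum. The induced endomorphism of $\gr V'_j$ has image $\prod_\vartheta\bar f(\eps^{-\nu-1}\vartheta)$ in $E_j$, where $\vartheta$ runs over the roots of $\Psi$. No factor vanishes, as no $\vartheta$ is algebraic over $\kappa_j$.
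\end{pf}

\section{The elementary divisors of $T_\ell$}

\subsection{Statement of the theorem}
In this section $\ell\in\cL$ and $v(\ell)=1$. Let $T$ be a split maximal torus of $G_{\Z_\ell}$, and let $U$ and $\overline U$ be the unipotent radicals of opposite Borel subgroups $B$ and $\overline B$ containing $T$. We use the lattice
$$V_\lambda(\Z_\ell)=\{f\in\Z_\ell[G],\ f(\bar bg)=\lambda(\bar b)f(g)\ \ \forall\,\bar b\in\overline B\},$$
on which $G$ acts by right translations. Let $M_\ell(\lambda)\simeq V_\lambda(\Z_\ell)^r$ be the module of forms of level $K'$ with values in this lattice. It is stable under $T^\natural=\ell^{|\lambda|}T_\ell$ and under the Hecke operators prime to $\ell$.

\begin{thm}\label{thmD}
Let $m\geq1$. There are $c,C>0$ such that, for all large $\ell\in\cL$ and all $k\geq\ell^2$, at least $ck^{r_G}$ dominant weights $\lambda$ with $|\lambda|\leq k$ satisfy
$$\rk_{Ck/\ell}\big((T^\natural)^m\,|\,M_\ell(\lambda)\big)\geq ck^N.$$
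\end{thm}

There are many forms of small weight with a nebentypus at $\ell$. We shall transport their exponents to large weights with the following form of Jensen's inequality.

\begin{lemma}\label{jensen}
Let $Y(z)$, $z\in\Z_\ell$, be a family of compact operators whose matrix entries are series $\sum y_az^a$ with $y_a\in\Z_\ell$ and $v(y_a)\geq a/2$. Let $y,L,n$ be positive integers with $4\mid n$ and $L\geq y/(\ell-1)+\log y$. If $\rk_LY(z_0)\geq n$ for some $z_0\in\Z_\ell$, then $\rk_{6L}Y(z)\geq n/2$ for all $z\in\{1,\dots,y\}$, with at most $8L$ exceptions.
\end{lemma}

\begin{pf}
Some minor $\Delta(z)$ of size $n$ has $v(\Delta(z_0))\leq nL$. Let $z_1,\dots,z_s$ be the exceptions. As $Y(z_i)$ is congruent modulo $\ell^{6L}$ to a matrix of rank $<n/2$, the Taylor coefficients of $\Delta$ at $z_i$ of order $<n/4$ have valuation $\geq6L\cdot n/4$.

Set $\Pi=\prod_i(z-z_i)^{n/4}$, and write $\Delta=\Pi Q+R$ with $\deg R<\deg\Pi$. Weierstrass division on discs of radius tending to $\ell^{1/2}$ gives $v(Q(z_0))\geq sn/8$. With $\Pi_i=\Pi/(z-z_i)^{n/4}$ we have $R=\sum_i\Pi_iR_i$, where $R_i$ is the Taylor polynomial of $\Delta/\Pi_i$ at $z_i$ of degree $<n/4$. Now
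$$\sum_{i'\neq i}v(z_i-z_{i'})\leq v\big((z_i-1)!\,(y-z_i)!\big)\leq\frac y{\ell-1},$$
and each term is at most $\log y$. So the Taylor coefficients of $1/\Pi_i$ of order $<n/4$ have valuation $\geq-nL/4$. Thus $v(R(z_0))\geq5nL/4$, which forces $sn/8\leq nL$.
\end{pf}

\subsection{Proof of Theorem \ref{thmD}}
Let $I\subset G(\Z_\ell)$ be the inverse image of $B(\F_\ell)$ and $t=\mu(\ell)^{-1}$. As $-\mu\in W\mu$, the double coset of $t$ is $T_\ell$. Restriction to $U$ embeds $V_\lambda(\Z_\ell)$ as a saturated submodule of the $\ell$-adic completion $A$ of $\Z_\ell[U]$. The element $\ell^{|\lambda|}t$ acts by $f(u)\mapsto f(t^{-1}ut)$. An element $g\in I$ acts by $f(u)\mapsto\lambda(\tau)f(u')$, where $ug\in\overline U\tau u'$ and $\tau\in T(A)$ is constant modulo $\ell$.

Let $\chi$ be a character of $T(\F_\ell)$ and $s\in X^*(T)\otimes\Z_\ell$. Replacing $\lambda(\tau)$ by $\chi(\bar\tau)\langle\tau\rangle^s$, where $\langle\tau\rangle\equiv1\bmod\ell$ is the principal part of $\tau$, we get the analytic principal series of weight $(\chi,s)$ (see \cite{Lo}). The weight $\lambda$ corresponds to $(\lambda\bmod(\ell-1),\lambda)$. The forms of level $I$ at $\ell$ with values in this module are a sum of at least $\ell^N$ copies of $A$. The double coset $ItI$ defines a compact integral operator $\mathcal U(\chi,s)$ on them. In each coordinate of $s$, the matrix entries of $\mathcal U$ and of its powers satisfy the hypothesis of Lemma \ref{jensen}.

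\medskip
{\it Step 1. If $\langle\lambda,\alpha^\vee\rangle\geq g$ for all simple roots $\alpha$, and $a+C<g$, then}
\begin{equation}\label{compare}
\rk_{a+C}\big((T^\natural)^m\big)\geq\rk_a\big(\mathcal U(\lambda)^{m+3}\big).
\end{equation}
A monomial in the root coordinates of $U$ whose weight has height $h$ is multiplied by $\ell^{2h}$ under $\ell^{|\lambda|}t$. If $h\leq g$ it lies in $V_\lambda(\Z_\ell)$, by Kostant's multiplicity formula. So, modulo $\ell^g$, the operator $\mathcal U$ has values in the $V_\lambda(\Z_\ell)$-valued forms.

On these forms consider $\mathcal U\,(T^\natural)^m\,{\rm Tr}\,\mathcal U$, where ${\rm Tr}$ is the trace from $I$ to $G(\Z_\ell)$. This is $\ell^{(m+2)|\lambda|}$ times the action of a function on $I\backslash G(\Q_\ell)/I$ with integer values in $[0,\ell^C]$. Its support consists of the classes of the elements
$$\gamma=t\,g_1\,t\cdots g_{m+1}\,t,\qquad g_i\in G(\Z_\ell).$$
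If all the $g_i$ lie in $(\overline UTU)(\Z_\ell)$, then $\gamma\in It^{m+2}I$ by induction, because $t\overline U(\Z_\ell)t^{-1}$ and $t^{-1}U(\Z_\ell)t$ are trivial modulo $\ell$. Otherwise $\ell^{(m+2)|\lambda|}\gamma$ vanishes modulo $\ell$, since $\ell^{|\lambda|}t$ reduces to the projector on the highest weight line. The Cartan invariant of $\gamma$ is then $(m+2)\mu$ minus a nonzero sum of positive coroots, so $\ell^{(m+2)|\lambda|}\gamma$ vanishes modulo $\ell^g$. Hence
$$\mathcal U\,(T^\natural)^m\,{\rm Tr}\,\mathcal U\equiv n_0\,\mathcal U^{m+2}\pmod{\ell^g}$$
for an integer $1\leq n_0\leq\ell^C$, and \eqref{compare} follows.

\medskip
{\it Step 2. For any $\chi$ and any dominant $\lambda_1$,}
\begin{equation}\label{neben}
\rk_{C(1+|\lambda_1|)}\big(\mathcal U(\chi,\lambda_1)^{m+3}\big)\geq\ell^N\dim V_{\lambda_1}.
\end{equation}
Indeed, the principal series of weight $(\chi,\lambda_1)$ contains a twist of $V_{\lambda_1}(\Z_\ell)$ by a character of $T(\F_\ell)$. On the corresponding forms $\mathcal U=\ell^{|\lambda_1|}[I_1tI_1]$, where $I_1$ is the pro-$\ell$ radical of $I$. By the braid and quadratic relations \cite{Vi}, $[I_1tI_1]$ has an inverse which is $\ell^{-C}$ times an integral combination of double cosets of bounded length. So $\mathcal U$ has on these forms an inverse of valuation $\geq-C(1+|\lambda_1|)$.

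\medskip
{\it Step 3.} Fix a basis of $X^*(T)$. Choose a cube of side $(\ell-1)y$, with $y\asymp k/\ell$, whose elements satisfy $|\lambda|\leq k$ and $\langle\lambda,\alpha^\vee\rangle\geq ck$ for all simple $\alpha$. Its elements with a given $\chi$ form a grid
$$s=s_0+(\ell-1)z,\qquad z\in\{1,\dots,y\}^{r_G}.$$
Set $L=\lfloor y/(16\cdot6^{r_G})\rfloor$. For $\ell$ large, $L\geq y/(\ell-1)+\log y$. Apply \eqref{neben} to a multiple $\lambda_1$ of $2\rho$ of size a small constant times $L$. We find $z^0\in\Z_\ell^{r_G}$ at which $\rk_L(\mathcal U^{m+3})\geq n$, where $n\gg\ell^Ny^N\gg k^N$. We may assume that $2^{r_G+2}$ divides $n$.

Now move the coordinates of $z^0$ into $\{1,\dots,y\}$ one after the other, using Lemma \ref{jensen}. At each step at least half of the values are allowed, $n$ is halved and $L$ is multiplied by $6$. So $\rk_y(\mathcal U^{m+3})\geq2^{-r_G}n$ for a proportion $\geq2^{-r_G}$ of the grid. We sum over $\chi$ and conclude by \eqref{compare}. \hfill$\Box$

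\section{A stratification of the spectrum}

\subsection{From symbols to algebraic representations}
The $b_i$ act on $V_\lambda(\Z_p)$ by multiples of $p$, so $\cD$ acts continuously on $V_\lambda(\Q_p)$. Give
$$Q_k=\prod_{|\lambda|\leq k}{\rm End}\,V_\lambda(\Q_p)$$
the quotient norm from $\cD$, and set $q=\dim Q_k\asymp k^D$. The next lemma is an approximation statement in the spirit of \cite{CE} and \cite{Fu}, for matrices which are allowed to vary with $k$.

\begin{lemma}\label{approx}
Let $0<\eta<1$, and let $\delta>0$ be small in terms of $\eta$, $r$ and $D$. Let $f\in M_r(\Lambda)$ and $s=\rk_{k^{1-\eta}}(f|\cQ^r)$. As $k\to\infty$, uniformly in $f$:
\begin{itemize}
\item[(i)] $\rk_k(f|Q_k^r)\geq(s-o(1))q$;
\item[(ii)] if $\rk_{k^{1+\delta}}(f|\cQ^r)=s$, then $\rk_{k^{1+\delta}/2}(f|Q_k^r)\leq(s+o(1))q$.
\end{itemize}
\end{lemma}

\begin{pf}
In $Q_k$, each $X_i$ satisfies a monic equation over $\Z$ of degree $2k+1$. By \eqref{symX}, $\gr Q_k$ is thus spanned over $\F_p[\eps^{\pm1}]$ by the monomials in $\xi$ of degree $\leq Ck$. The symbol of a nonzero $a\in\Lambda$ has degree $\leq v(a)$ in $\xi$, so its cokernel on $\gr Q_k$ has rank $O(v(a)k^{D-1})$. Therefore
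\begin{equation}\label{scalar}
\rk_{v(a)}(a|Q_k)\geq\big(1-C\,v(a)/k\big)q.
\end{equation}

Set $n=k^{1+\delta}$, and let $\Lambda_{>n}$ be the ideal of elements of valuation $>n$. Call a quantity {\it small} if it is $O(k^{1-c})$ for some $c>0$. Let $a,b\in\Lambda$ with $v(a)\ll k^{1-c}$. The group $\Lambda/(a\Lambda+\Lambda_{>n})$ has length $O(k^{1-c}n^D)$, whereas $\Lambda/\Lambda_{>n'}$ has length $\gg n'^{\,D+1}$. So there are $u,w\in\Lambda$ with
$$bw\equiv au\bmod\Lambda_{>n},\qquad v(w)\ll(k^{1-c}n^D)^{1/(D+1)}.$$
This valuation is small if $D\delta<c$. The same holds with left and right exchanged.

We may therefore perform Gaussian elimination modulo $\Lambda_{>n}$ with any pivot of small valuation. The number of steps is bounded, so a fixed small $\delta$ suits all of them. After $i$ pivots we obtain
$$PfP'\equiv{\rm diag}(a_1,\dots,a_i,f_i)\bmod\Lambda_{>n},$$
with $v(a_1),\dots,v(a_i)$ small. Here $P$ and $P'$ are products of boundedly many elements of ${\rm GL}_r(\Lambda)$ and diagonal matrices with entries of small valuation. By \eqref{sylv}, $PfP'$ has at least $s$ small exponents on $\cQ^r$. So if $i<s$, the block $f_i$ has an entry of small valuation, and we can go on until $i=s$. Under the assumption of (ii), $\rk_n(PfP')\leq s$, so $f_s\equiv0$. Both assertions now follow from \eqref{scalar} and \eqref{sylv} on $Q_k^r$.
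\end{pf}

\subsection{Hecke operators of small degree}\label{short}
For $0\leq n\leq k$, set
$$\cM_n=\bigoplus_{|\lambda|=n}M(\lambda,K')^{\dim V_\lambda}.$$
This is the space of forms with values in the sum of the $V_\lambda$-isotypic parts of $\C[G]$ with $|\lambda|=n$. As $\mu$ is fixed by diagram automorphisms, $\cM_n$ is defined over $\Q$. We have $Q_k^r\simeq\bigoplus_n\cM_n\otimes\Q_p$ as $\HH$-modules.

Let $\cX$ be the set of pairs $x=(\psi,n)$, where $\psi:\HH\to\overline\Q$ occurs in $\cM_n$. The group ${\rm Gal}(\overline\Q/\Q)$ acts on $\cX$, and we view the elements of $\HH$ as functions on $\cX$. For $\Sigma\subset\cX$, let $\vol(\Sigma)$ be the total dimension of the corresponding eigenspaces. Let $\Sigma_n$ and $\Sigma_{\leq n}$ be the parts of $\Sigma$ where the second coordinate is $n$, or is $\leq n$. Then $\vol(\cX)=rq$, and we fix $C_0$ with $\vol(\cX_n)\leq C_0q/k$.

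For an integer $a=\prod\ell^{a_\ell}$ with prime factors in $\cL$, set $T_a=\prod T_\ell^{a_\ell}$. For $b\geq1$, let $H_b\subset\HH$ be the free abelian group with basis the elements $a^kT_a$, $a\leq k^b$. We call these elements {\it monomials}. They preserve a lattice at every prime, and $\deg T_\ell\leq\ell^C$. Hence:
\begin{equation}\label{height}
\begin{array}{c}\text{the values of a monomial on $\cX$ are algebraic integers}\\ \text{whose conjugates have absolute value }\leq\exp(Ck\log k).\end{array}
\end{equation}
Let $u_b(\Sigma)$ be the dimension of the $\overline\Q$-span of $H_b$ in the functions on $\Sigma$. If $\Sigma$ is Galois stable, this is also the dimension of the $\Q$-span.

\begin{prop}\label{strat}
Assume that no branch sees the weight. Then there are an integer $b$ and an unbounded sequence of integers $k$ for which the following holds. There are a partition $\cX=\Sigma^0\sqcup\dots\sqcup\Sigma^r$ into Galois stable sets, possibly empty, and numbers $\tau_1,\dots,\tau_r>0$, such that $\vol(\Sigma^0)=o(q)$ and, for $i\geq1$:
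\begin{itemize}
\item[(a)] $u_{b+1}(\Sigma^i)\leq k^{1/100}\,\tau_i$;
\item[(b)] $u_b(\Sigma)\geq\tau_i\,\vol(\Sigma)\,k/(C_0q)$ for all $n$ and all $\Sigma\subset\Sigma^i_n$.
\end{itemize}
\end{prop}

In other words, on each stratum the Hecke operators of small degree have nearly as many degrees of freedom for a single $n$ as for all $n$ together.

\begin{pf}
We shall twice use the following remark. Given elements $f_j\in\cA$ indexed by some branches, there is a combination $f=\sum p^{a_j}f_j$, with bounded $a_j\geq0$, such that $w_j(f)\leq w_j(f_j)+C$ for all these $j$. Indeed, for each valuation, at most one value of $a$ can cause a cancellation in a sum $f'+p^af''$.

\medskip
{\it Choice of the scale.} For $s>0$, let $h_j(s,b)$ be the length of the finite group $H_b/\{t,\ w_j(t)>k^s\}$. It increases with $s$ and $b$, and $1\leq h_j(s,b)\ll k^{s(D+1)}$ because $w_j\geq v$. Along a nonprincipal ultrafilter on the integers $k$, set
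$$\phi_j(s)=\sup_b\,\lim\,\frac{\log h_j(s,b)}{\log k}.$$
These increasing functions have a common point of continuity $s_0$. Replacing $k$ by $\lfloor k^{s_0}\rfloor$, we may assume $s_0=1$. Set $\gamma_j=\phi_j(1)$. Fix $\theta>0$ such that $10\theta$ is less than $1/100$ and less than the nonzero differences between the $\gamma_j$. We can then choose $\eta<\theta$, next $b$, and next $\delta$ as in Lemma \ref{approx}, so that for an unbounded sequence of $k$ and all $j$,
\begin{equation}\label{scale}
h_j(1-2\eta,b)\geq k^{\gamma_j-\theta},\qquad h_j(1+2\delta,b+1)\leq k^{\gamma_j+\theta}.
\end{equation}

\medskip
{\it The sets $Z(\gamma)$.} Let $\gamma$ be one of the $\gamma_j$, and set $\beta(\gamma)=\sum_{\gamma_j\leq\gamma}\dim V_j$. Let $\Gamma\subset H_{b+1}$ be the subgroup of the $t$ such that $w_j(t)>k^{1+2\delta}$ whenever $\gamma_j\leq\gamma$. It has colength $\leq rk^{\gamma+\theta}$. Let $Z(\gamma)\subset\cX$ be the set of common zeros of the elements of $\Gamma$ whose coefficients have absolute value $<p^k$. These sets are Galois stable and increase with $\gamma$. We claim that
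\begin{equation}\label{Z}
u_{b+1}(Z(\gamma))\leq rk^{\gamma-1+\theta},\qquad\vol(Z(\gamma))\geq(\beta(\gamma)-o(1))q.
\end{equation}
Consider the box of elements of $H_{b+1}$ with coefficients in $[0,p^k)$. They have at least $p^{k\,u_{b+1}(Z(\gamma))}$ distinct restrictions to $Z(\gamma)$, and two of them which are congruent modulo $\Gamma$ have the same restriction. This gives the first inequality.

If $\gamma_j>\gamma$, the box surjects onto $H_{b+1}/\{w_j>k^{1-2\eta}\}$, which is larger than $H_{b+1}/\Gamma$ by \eqref{scale}. So one of the equations of $Z(\gamma)$ has $w_j\leq k^{1-2\eta}$. By the remark, some combination $t'$ of these equations has $w_j(t')\leq k^{1-2\eta}+C$ for all such $j$. Choose at most $rq$ equations defining $Z(\gamma)$. Avoiding at most $rq$ affine hyperplanes, we find a combination $t''$ of them, with integer coefficients in $[0,rq]$, such that $t=t'+p^kt''$ vanishes exactly on $Z(\gamma)$.

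By Proposition \ref{branch} (ii), Lemma \ref{approx} (ii) applies to $t^r$ with $s=r-\beta(\gamma)$. Let $n=rq-\vol(Z(\gamma))$. The product of the $n$ nonzero eigenvalues of $t^r$ on $Q_k^r$ is a nonzero rational integer, of valuation $O(qk\log k)$ by \eqref{height}. It is also the trace of $\wedge^n(t^r)$, so its valuation is at least $(n-(s+o(1))q)\,k^{1+\delta}/2$. Hence $n\leq(s+o(1))q$, which proves \eqref{Z}.

\medskip
{\it The strata.} Let $Z'$ and $\beta'$ be the set and the number attached to the value preceding $\gamma$; if there is none, $Z'=\emptyset$ and $\beta'=0$. Set $\tau=k^{\gamma-1-5\theta}$. On the subsets of $(Z(\gamma)\smallsetminus Z')_n$, consider the function
$$\Sigma\mapsto\tau\,\vol(\Sigma)\,k/(C_0q)-u_b(\Sigma).$$
It is supermodular, so it has a largest maximizer $\Omega_n$, which is Galois stable. Comparing with the empty set, we get $u_b(\Omega_n)\leq\tau$. Set $\Omega=\bigcup\Omega_n$. The stratum attached to $\gamma$ is
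$$Z(\gamma)\smallsetminus(Z'\cup\Omega).$$
It satisfies (a) by \eqref{Z}. It satisfies (b) by comparing $\Omega_n$ with $\Omega_n\cup\Sigma$. For the largest $\gamma$, the complement of $Z(\gamma)$ has volume $o(q)$. So it only remains to show that $\vol(\Omega)=o(q)$.

Let $j$ be a branch with $\gamma_j\geq\gamma$. The group $H_b/\{w_j>k^{1-2\eta}\}$ is killed by $p^k$, so it needs at least $k^{\gamma-1-\theta}$ generators. Lifting a minimal set of generators, we get a direct summand of $H_b\otimes\Z_p$ of at least this rank, whose primitive elements have $w_j\leq k^{1-2\eta}$. The polynomials $f(Y)$ of degree $\leq k^{1-2\eta}$ with coefficients in this summand form a module of rank $\geq k^{\gamma-3\theta}$. We ask that $f(n+\langle\rho,\mu\rangle)$ vanish on $\Omega_n\cup Z'_n$ for each $n$. By \eqref{Z} for $Z'$, these are $O(k\tau)=O(k^{\gamma-5\theta})$ linear conditions over $\Q$. So there is a primitive solution $f_j$.

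The operator ${\rm Res}(f_j)$ kills the eigenspaces in $Q_k^r$ belonging to $\Omega\cup Z'$, and $w_j({\rm Res}(f_j))\leq|W|k^{1-2\eta}$ by Lemma \ref{nocancel}. By the remark, we obtain one $F\in\cA$ which kills these eigenspaces and has $w_j(F)\leq Ck^{1-2\eta}$ whenever $\gamma_j\geq\gamma$.

Now $F$ is a polynomial of degree $O(k^{1-2\eta})$ in the $z_i$, with coefficients in $M_r(\Lambda)$. Truncate the series $\log(1+b_i)$ in degree $k^2$. This gives an integer $a=O(k^{1-2\eta}\log k)$ and $\widetilde F\in M_r(\Lambda)$ with $v(\widetilde F-p^aF)>k$. By Proposition \ref{branch} (ii),
$$\rk_{k^{1-\eta}}(\widetilde F|\cQ^r)\geq r-\beta'.$$
By Lemma \ref{approx} (i), $F$ has rank $\geq(r-\beta'-o(1))q$ on $Q_k^r$. Thus $\vol(\Omega)+\vol(Z')\leq(\beta'+o(1))q$, and we conclude by \eqref{Z} for $Z'$.
\end{pf}

\section{End of the proof of Theorems A and B}

By \S\ref{reduction}, we only have to prove Theorem \ref{key}. Assume that no branch sees the weight, and let $k$ tend to infinity in the sequence of Proposition \ref{strat}. Set $g=4\lfloor k^{9/10}\rfloor$, and let $\mathcal P$ be the set of $\ell\in\cL$ with $k^{1/3}\leq\ell\leq2k^{1/3}$. By Chebotarev's theorem, $|\mathcal P|\gg k^{1/3}/\log k$. From now on, valuations are $\ell$-adic.

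For $\ell\in\mathcal P$, let $L_n\subset\cM_n\otimes\Q_\ell$ be the lattice $\bigoplus_{|\lambda|=n}M_\ell(\lambda)^{\dim V_\lambda}$. Filter it by its intersections with the subspaces attached to $\Sigma^0\cup\dots\cup\Sigma^i$, and let $L^i_n$ be the graded pieces. They are stable under $H_{b+1}$ and under $\ell^nT_\ell$.

\begin{prop}\label{descent}
Fix $\eta>0$ and $i\geq1$. For all $n\leq k$ with $o(k)$ exceptions, we have
$$\rk_{g/4}(\ell^nT_\ell\,|\,L_n^i)\leq\eta\,q/k$$
for all $\ell\in\mathcal P$ with $O(k^{1/4}\log k)$ exceptions.
\end{prop}

\begin{pf}
Write $\Sigma=\Sigma^i$, $\tau=\tau_i$ and $L=L^i_n$. By (a), the numbers $u_{b+1}(\Sigma_{\leq n})-u_{b+1}(\Sigma_{\leq n-g})$ add up to at most $gk^{1/100}\tau$. So, discarding $o(k)$ values of $n$, we may assume that
\begin{equation}\label{incr}
u_{b+1}(\Sigma_{\leq n})-u\leq k^{-1/20}\tau,\qquad\text{where }u=u_{b+1}(\Sigma_{\leq n-g}).
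\end{equation}

\medskip
{\it Step 1. For most $\ell$, there is a direct summand $H'\subset H_b\otimes\Z_\ell$, of corank $o(\tau)$, such that $\ell^nT_\ell\,tL\subset\ell^{3g/4}L$ for all $t\in H'$.}

Choose monomials $t_1,\dots,t_u\in H_{b+1}$ and points $y_1,\dots,y_u\in\Sigma_{\leq n-g}$ with $\Delta=\det(t_a(y_{a'}))\neq0$. They do not depend on $\ell$. By \eqref{height} and the product formula, for all $\ell$ with $O(k^{1/4}\log k)$ exceptions there is an embedding $\overline\Q\to\overline\Q_\ell$ such that $v(\Delta)\leq uk^{3/4}$.

On $\bigoplus\Q_\ell t_a$, compare the norm of the coefficients with the sup norm on the points $y_{a'}$. These two norms have a common orthogonal basis. On its vectors, the differences between the two valuations are nonnegative and add up to at most $v(\Delta)$. So the two valuations differ by at most $g/4$ on a subspace $E$ of codimension $\leq4uk^{3/4}/g=o(\tau)$.

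We have $T_\ell H_b\subset H_{b+1}\otimes\Q$. Let $H'$ be the set of $t\in H_b\otimes\Z_\ell$ such that $T_\ell t$ agrees on $\Sigma_{\leq n}$ with an element of $E$. By \eqref{incr} it has corank $o(\tau)$. For $t\in H'$, the function $\ell^{n-g}T_\ell t$ is integral on $\Sigma_{\leq n-g}$. So it agrees on $\Sigma_{\leq n}$ with an element of $\ell^{-g/4}\sum\Z_\ell t_a$. As $\HH$ acts semisimply and the $t_a$ preserve $L$, Step 1 follows.

\medskip
{\it Step 2.} Set $c=\eta/(4C_0)$. View $\Sigma_n$ as a multiset, each point $x$ being repeated $\vol(x)$ times. By (b), any part of it with at least $\eta q/(4k)$ elements has $u_b\geq c\tau$. So we may remove successively packets of $\lceil c\tau\rceil$ points, on each of which $H_b$ has full rank, until fewer than $\eta q/(4k)$ points are left. There are $O(q/(k\tau))$ packets. For each packet choose a nonzero maximal minor of the matrix of values of the monomials of $H_b$. The product $\Delta'$ of these minors does not depend on $\ell$. By \eqref{height}, it is a nonzero algebraic integer whose conjugates have absolute value $\leq\exp(Cq\log k)$.

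Suppose that $\ell$ is as in Step 1 and that $\rk_{g/4}(\ell^nT_\ell|L)>\eta q/k$. Then $L$ has a direct summand $L'$ of rank $>\eta q/k$ with $\ell^{g/4}L'\subset\ell^nT_\ell L$. Hence $tL'\subset\ell^{g/2}L$ for $t\in H'$. Fix any embedding $\overline\Q\to\overline\Q_\ell$, and set $a(x)=\min_{t\in H'}v(t(x))$. As the residue field of $\overline\Z_\ell$ is infinite, some $\overline\Z_\ell$-combination $t$ of $\ell^{g/2}$ and of elements of $H'$ has $v(t(x))=\min(a(x),g/2)$ for all $x\in\Sigma_n$. Its determinant on $L$ gives
$$\sum_{x\in\Sigma_n}\vol(x)\min(a(x),g/2)\geq\frac{\eta q}k\cdot\frac g2.$$
The points with $a(x)<cg$ contribute at most half of the right hand side. So the points with $a(x)\geq cg$ have volume $\geq\eta q/(2k)$, and at least $\eta q/(4k)$ of them lie in the packets.

If a packet contains $s$ such points, all its maximal minors have valuation $\geq(s-{\rm corank}\,H')\,cg$. To see this, compute them in a basis of $H_b\otimes\Z_\ell$ extending a basis of $H'$. Summing over the packets, we get
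$$v(\Delta')\geq(\eta/4-o(1))\,c\,g\,q/k$$
at every place above $\ell$. By the product formula, this happens for only $O(k^{1/10}\log k)$ primes $\ell$.
\end{pf}

\subsection{Proof of Theorem \ref{key}}
Fix $\eta>0$. By averaging over $\mathcal P$, there is one prime $\ell\in\mathcal P$ such that the inequality of Proposition \ref{descent} holds for all $i\geq1$ and all $n$, with $o(k)$ exceptions. For such an $n$, the endomorphism $\ell^nT_\ell$ of $L_n$ is congruent modulo $\ell^{g/4+1}$ to the sum of a strictly block triangular map and an integral map of rank $\leq r\eta q/k+\vol(\Sigma_n^0)$. There are $r+1$ blocks, and the exceptional $n$ contribute $o(q)$. Therefore
$$\sum_{n\leq k}\rk_{g/4}\big((\ell^nT_\ell)^{r+1}\,|\,L_n\big)\leq r(r+1)\,\eta\,q+o(q).$$

On the other hand, apply Theorem \ref{thmD} with $m=r+1$. For $k$ large we have $k\geq\ell^2$ and $Ck/\ell\leq g/4$. Each weight given by that theorem has $\dim V_\lambda\gg k^N$. So the same sum is
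$$\gg k^{r_G}\cdot k^N\cdot k^N\gg q,$$
with a constant that does not depend on $\eta$. This is a contradiction for $\eta$ small. Theorem \ref{key} is proved, and with it Theorems A and B. \hfill$\Box$

\end{document}
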